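# Twisted induction and the Jordan decomposition of characters

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $G$ be a connected reductive group over $\bar{\mathbb F}_p$, let $F:G\to G$ be an endomorphism some power of which is a Frobenius map, and let $G^*$ be the dual group. For a semisimple $s\in G^{*F}$, let $\mathcal E(G^F,s)$ be its rational series and $Z(s)$ its centralizer in $G^*$. Lusztig's Jordan decomposition matches $\mathcal E(G^F,s)$ with the unipotent representations of $Z(s)^F$ so that multiplicities in representations induced from maximal tori agree up to sign. It is proved in [L1] for connected centre and in [L2], [L3] in general.

Our main result, Theorem 5.2, replaces maximal tori by arbitrary $F$-stable Levi subgroups $L$. It provides bijections $J_G,J_L$ with
$$J_G\circ\epsilon_G\epsilon_LR_L^G=\epsilon_{Z(s)}\epsilon_{Z_L(s)}R_{Z_L(s)}^{Z(s)}\circ J_L .$$
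There is no hypothesis on the centre, the type, or the field. The construction respects automorphisms. For a Frobenius map, a single family of bijections serves for all inclusions of Levi subgroups and all parabolic subgroups. The same method proves the conjecture of Cabanes and Enguehard on $e$-cuspidality [CE1, 1.11], and shows that the $e$-Harish-Chandra series partition all irreducible representations of $G^F$ (Theorem 6.2). For unipotent representations the latter is due to [BMM].

The displayed formula was known for classical groups with connected centre and in most exceptional cases with connected centre (see [GM, §4.7]). For special linear and unitary groups see [B], [Ca], and for Harish-Chandra induction see [So], [AM]. Lusztig and Yun [LY] obtained a Jordan decomposition from Hecke categories, with the endoscopic group in place of $Z(s)$. The closest work is that of Eteve [E2], who refines [LY] by categorical traces and relates these to Deligne–Lusztig induction. No priority is claimed here for an endoscopic form of the formula. The passage to $Z(s)$ itself needs a further step, because duality inverts the diagram automorphism.

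We compare two Hecke categories, one for $G$ and one for all the $Z(s)$, with [LY] as the main input. The description of representations by a trace of Frobenius goes back to Lusztig and appears in [E1], [Z], [GRV]. We prove an additive version, using the twisted horizontal trace of [BPW]. We then vary $q$; for unipotent representations a generic $q$ is also treated in [E3]. The counting argument of [L3] is not used. We do not prove equivariance under Galois automorphisms, for which see [R] in type $C$.

**0.2. Notation.** Coefficients are in $\mathbb K=\bar{\mathbb Q}_l$, $l\ne p$. For a reductive group $H$, we write $H^0$ for the identity component, $\operatorname{cen}(H)$ for the centre, and $\epsilon_H$ for $(-1)$ to the relative $F$-rank of $H^0$. Let $\mathcal U(H^F)$ be the set of irreducible representations of $H^F$ lying over a unipotent representation of $H^{0F}$.

Let $U$ be the unipotent radical of a parabolic subgroup of $H^0$. Let $M\subset H$ be an $F$-stable subgroup normalizing $U$ such that $M^0$ is a Levi complement. As in [DM], we set
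$$\mathbb Y=\{gU\in H/U;\ g^{-1}F(g)\in UF(U)\},\qquad R_M^H(\lambda)=\sum_i(-1)^iH^i_c(\mathbb Y)\otimes_{M^F}\lambda .$$

For a stack $\mathcal X$, $D(\mathcal X)$ is the bounded constructible derived category and $\operatorname{Hom}^\bullet(A,A')=\bigoplus_i\operatorname{Hom}(A,A'[i])$. A graded space is *even* if it vanishes in odd degrees. For smooth $f$, the left adjoint $f_\sharp$ of $f^*$ is an even shift of $f_!$.

## Contents

1. Preliminaries.
2. The trace category.
3. Twisted induction.
4. Comparison of Hecke categories.
5. Jordan decomposition.
6. Cuspidal pairs.

## 1. Preliminaries

**1.1.** Fix $F$-stable maximal tori and Borel subgroups $T\subset B\subset G$ and $T^*\subset B^*\subset G^*$, with common Weyl group $W$. On the characters of $T$, $F$ acts as $q\phi$, where $q>1$ and $\phi$ has finite order. We embed $\mathbb Q(q)$ in $\mathbb K$.

We replace all varieties by their perfections, which does not affect sheaves. Then $F$ and the dual endomorphism $F^\vee$ of $G^*$ are invertible. *On $G^*$ we define $F$ to be $(F^\vee)^{-1}$.* This changes neither the fixed points nor the varieties $\mathbb Y$, and $F$ now acts on $W$ in the same way for both groups.

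Fix $n$ prime to $p$ and let $T_n^*=\{t\in T^*;t^n=1\}$. We identify $T^*_n$ with the set of rank one character sheaves on $T$ of order dividing $n$, compatibly with the duality of finite tori. This respects $W$ and direct image by $F$. We treat two *settings* together.

(I) For $H\subset G$ let $\mathcal Y_H=[\mathrm{pt}/H]$. Let $\mathcal Y=\mathcal Y_G$ and $\mathcal X=[\mathrm{pt}/\tilde B]$, where $\tilde B$ is the pullback of $B\to T$ by the $n$-th power map of $T$.

(II) For $H\subset G^*$ let $\mathcal Y_H=[\{s\in H;s^n=1\}/H]$, the action being conjugation. Let $\mathcal Y=\mathcal Y_{G^*}$ and $\mathcal X=\mathcal Y_{B^*}$.

In both, $\mathcal X\to\mathcal Y$ is smooth and proper. Let $\mathcal X^k$ be its $k$-fold fibre product. The category $\mathcal D=D(\mathcal X^2)$ is monoidal under convolution $*$, with monoidal autoequivalence $\Phi=F_*$. In (I) it is a direct sum of the monodromic Hecke categories of [LY]. In (II) the fibre of $\mathcal X\to\mathcal Y$ at $s$ is a disjoint union of flag varieties of $Z(s)^0$, which are permuted freely by the abelian group $Z(s)/Z(s)^0$.

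Let $\Lambda$ be the stack of fixed points of $F$ on $\mathcal Y$. By Lang's theorem, a simple sheaf on $\Lambda$ is, in (I), an irreducible representation of $G^F$. In (II) it is a conjugacy class of pairs $(s,u)$ with $s\in G^{*F}$, $s^n=1$, $u\in\operatorname{Irr}(Z(s)^F)$.

**1.2.** Stratify $\mathcal X^2$ by relative position. The irreducible local systems on components of strata are indexed by $a=(w,t)\in W\times T_n^*$. Here $t$ is the label (monodromy, or image of $s$ in $T^*$) at the second point and $wt$ is the label at the first. Place such a local system in degree $0$, and let $\Delta_a,\nabla_a,E_a$ be its $!$-, $*$- and intersection cohomology extensions. Let $d(a)$ be the relative dimension of its support over $\mathcal X$.

The unit object is $1=\bigoplus_t1_t$, and $\operatorname{End}^\bullet(1_t)=R=\operatorname{Sym}V$. Here $V$, in degree $2$, is the character group of $T$, resp. $T^*$, tensored with $\mathbb K$. The ring $R$ acts on each object of $\mathcal D$ on the left and on the right. The space $\operatorname{Hom}^\bullet(\Delta_a,\nabla_{a'})$ is zero for $a\ne a'$. For $a=a'=(w,t)$ it is the bimodule $R_w$, free of rank one with the two actions differing by $w$.

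Let $\mathcal D^\Delta$, resp. $\mathcal D^\nabla$, consist of the iterated extensions of even shifts of the $\Delta_a$, resp. $\nabla_a$. Then $A\in\mathcal D^\Delta$ if and only if every $\operatorname{Hom}^\bullet(A,\nabla_a)$ is even and free over $R$. By induction on the number of extensions:

(a) *For $A\in\mathcal D^\Delta$, $A'\in\mathcal D^\nabla$, the bimodule $\operatorname{Hom}^\bullet(A,A')$ is even and has a finite filtration by shifts of the $R_w$.*

Let $\mathcal S$ be the category of direct sums of even shifts of the $E_a$, with morphisms $\operatorname{Hom}^\bullet$. We adjoin formal shifts $K\langle i\rangle$, $i\in\mathbb Z$, with $\operatorname{Hom}^j(K\langle i\rangle,K'\langle i'\rangle)=\operatorname{Hom}^{j+i'-i}(K,K')$. These only relabel degrees. Geometric constructions are always applied to the underlying even complexes, so no signs arise. We set $IC_a=E_a\langle d(a)\rangle$ and $\mathbb E=\bigoplus_aIC_a$.

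**1.3.** Let $W_t$ be the Weyl group of $Z(t)^0$. A *block* is a set $wW_t\times\{t\}$, regarded as an arrow from $t$ to $wt$. The blocks form a groupoid. We use the following known facts. In (I) they are proved in [LY, §§3–5, 7–9]. In (II) they follow from the case of trivial monodromy for the groups $Z(t)^0$, which goes back to [S].

(a) *$\mathcal S$ lies in $\mathcal D^\Delta\cap\mathcal D^\nabla$. Each of $\mathcal S,\mathcal D^\Delta,\mathcal D^\nabla$ is stable under convolution with $\mathcal S$ on either side. The object $\Delta_{(w,t)}$ is invertible as an arrow from $t$ to $wt$, its inverse being an even shift of $\nabla_{(w^{-1},wt)}$.*

(b) *$\mathcal S$ is the direct sum of the subcategories generated by the blocks, and convolution multiplies blocks. Each block $\beta$ has a unique shortest element, whose $IC$ object $E_\beta$ is invertible. Convolution with $E_\beta$ permutes the $IC_a$ according to multiplication by that element.*

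(c) *The subcategory $\mathcal S_t$ of the block $W_t\times\{t\}$ is equivalent, as a graded monoidal category with $\operatorname{End}^\bullet(1_t)=R$, to the category of Soergel bimodules for $W_t$ acting on $V$. The object $IC_{(w,t)}$ goes to the indecomposable bimodule indexed by $w$.*

**1.4.** A *resolution* of $A\in\mathcal D^\Delta$ is a sequence of distinguished triangles $A^i\to C^i\to A^{i+1}\to$ with $A^0=A$, $A^i\in\mathcal D^\Delta$, $C^i\in\mathcal S$, and $A^i=0$ for large $i$.

Resolutions exist. The fibre of $E_a\to\nabla_a$ is in $\mathcal D^\nabla$, so by 1.2(a) any map $A\to\nabla_a[2i]$ lifts to $E_a[2i]$. Lifting bases of all the modules $\operatorname{Hom}^\bullet(A,\nabla_a)$ gives a map $A\to C^0$. It induces surjections on $\operatorname{Hom}^\bullet(-,\nabla_a)$ and is an isomorphism on the open strata of the support. So its cone is in $\mathcal D^\Delta$ and has smaller support, and we can continue. For $A=\Delta_a$ we get $C^0=E_a$, the other $C^i$ being supported on the boundary of the stratum.

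Let $h(A)$ be the $\mathcal S$-module $\operatorname{Hom}^\bullet(A,-)$. By 1.2(a), $h(C^\bullet)$ is a projective resolution of $h(A)$. For the same reason, a morphism $A\to A'$ of even degree extends step by step to morphisms between the triangles of two resolutions. The resulting chain map lifts the map on $h$, so it is unique up to homotopy. By 1.3(a), convolution with an object of $\mathcal S$ carries resolutions to resolutions. Thus $A\mapsto C^\bullet$ is a functor to the homotopy category $K^b(\mathcal S)$, compatible with convolution by $\mathcal S$ on both sides.

## 2. The trace category

**2.1.** Let $\mathcal X^k_\Lambda=\mathcal X^k\times_{\mathcal Y}\Lambda$. The projection $\mathsf p:\mathcal X_\Lambda\to\Lambda$ is proper and $F$ acts on its fibres. The map $\mathsf r:\mathcal X_\Lambda\to\mathcal X^2$, $x\mapsto(x,Fx)$, is smooth, being a base change of the graph of $F$ on $\mathcal X$. Set $\operatorname{ch}=\mathsf p_*\mathsf r^*:\mathcal D\to D(\Lambda)$.

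By base change, $\operatorname{ch}(K_1*\dots*K_k)$ is the direct image from $\mathcal X^k_\Lambda$ of
$$K_1(x_1,x_2)\otimes\dots\otimes K_k(x_k,Fx_1).$$
The substitution $(x_1,\dots,x_k)\mapsto(x_2,\dots,x_k,Fx_1)$ therefore gives natural isomorphisms
$$c_{N,K}:\operatorname{ch}(N*K)\to\operatorname{ch}(K*\Phi N),\qquad c_{1,K}=1,\quad c_{N*N',K}=c_{N',K*\Phi N}\,c_{N,N'*K}.$$

Let $\mathcal E$ be the set of simple sheaves occurring in $\operatorname{ch}(\mathbb E)$, or equivalently in some $\operatorname{ch}(\Delta_a)$. The latter complexes are the cohomology of Deligne–Lusztig varieties. So by [DL], in (I) $\mathcal E$ is the union of the $\mathcal E(G^F,s)$ with $s^n=1$. In (II) it consists of the pairs $(s,u)$ with $u\in\mathcal U(Z(s)^F)$.

**2.2.** Let $v$ be an indeterminate. Let $\Phi_v$ agree with $\Phi$ on objects and send a homogeneous morphism $g$ to $v^{\deg g}\Phi(g)$. For $K,K'\in\mathcal S$ let $\mathcal T_v(K,K')$ be the graded $\mathbb K[v,v^{-1}]$-module generated by bilinear symbols
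$$\eta\otimes\psi,\qquad \eta\in\operatorname{Hom}^\bullet(1,N*M),\quad\psi\in\operatorname{Hom}^\bullet(M*K*\Phi N,K'),\quad M,N\in\mathcal S,$$
with the relations $(g*f)\eta\otimes\psi=\eta\otimes\psi(f*K*\Phi_vg)$ for morphisms $f,g$ of $\mathcal S$. These modules form a category $\mathcal T_v$ under
$$(\eta'\otimes\psi')(\eta\otimes\psi)=(N*\eta'*M)\eta\otimes\psi'(M'*\psi*\Phi N').$$
Let $\mathcal T$ be its specialization at $v=1$. The formula
$$\tau(\eta\otimes\psi)=\operatorname{ch}(\psi)\circ c_{N,M*K}\circ\operatorname{ch}(\eta*K)$$
respects the relations and the composition, by the naturality and multiplicativity of $c$. We show in 2.3 and 2.4:

(a) *$\tau:\mathcal T(K,K')\to\operatorname{Hom}^\bullet(\operatorname{ch}K,\operatorname{ch}K')$ is bijective.*

(b) *Multiplication by $v-1$ is injective on $\mathcal T_v(K,K')$.*

**2.3.** Consider the diagram
$$\begin{array}{ccccc}
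\mathcal X^2\times\mathcal X^2&\leftarrow&\mathcal X^4&\to&\mathcal X^2\\
\nu\uparrow&&\uparrow&&\uparrow\mathsf r\\
\mathcal X^3&\leftarrow&\mathcal X^3_\Lambda&\to&\mathcal X_\Lambda\\
\mu\downarrow&&\downarrow&&\downarrow\mathsf p\\
\mathcal X^2&\leftarrow&\mathcal X^2_\Lambda&\to&\Lambda .
\end{array}$$
The top row sends $(x,y,y',x')$ to $((x,y),(y',x'))$ and to $(x,x')$. In the middle row a point is written $(z,x,y)$ and is sent on the right to $x$. The upward maps are given by $y'=Fz$, $x'=Fx$, and the downward maps forget $x$. All four squares are Cartesian. The upward maps are smooth, and the downward and rightward maps are proper.

Each row defines a functor: pull back to the middle, tensor with $K(y,y')$ or $K(y,Fz)$, and push forward to the right. Call these $\Theta_1,\Theta_2,\Theta_3$ from top to bottom. We have
$$\Theta_1(M\boxtimes N)=M*K*N,\qquad\Theta_3=\operatorname{ch}(-*K),\qquad\mu_*\nu^*(M\boxtimes\Phi N)=N*M.$$
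Base change gives $\mathsf r^*\Theta_1\cong\Theta_2\nu^*$ and $\mathsf p_*\Theta_2\cong\Theta_3\mu_*$. Their composite is an isomorphism $c:\Theta_3\mu_*\nu^*\to\operatorname{ch}\Theta_1$, which equals $c_{N,M*K}$ on $M\boxtimes\Phi N$. The maps deduced by adjunction,
$$\mathsf r_\sharp\Theta_2\to\Theta_1\nu_\sharp,\qquad\mathsf p^*\Theta_3\to\Theta_2\mu^*,$$
are again isomorphisms, by smooth and proper base change and the projection formula.

Let $\mathcal P_0=\nu_\sharp\mu^*1$, with adjunction map $\eta_0:1\to\mu_*\nu^*\mathcal P_0$. We conclude that $\Theta_1\mathcal P_0$ is the value at $\operatorname{ch}K$ of the left adjoint $\mathsf r_\sharp\mathsf p^*$ of $\operatorname{ch}$, the unit of adjunction being $c\circ\operatorname{ch}(\eta_0*K)$.

Let $\mathcal S^2$ be the category of sums of objects $M\boxtimes N$ with $M,N\in\mathcal S$. Its morphisms are given by the Künneth formula. For $\mathcal P\in D(\mathcal X^2\times\mathcal X^2)$ let $H(\mathcal P)=\operatorname{Hom}^\bullet(\Theta_1\mathcal P,K')$, and let $h(\mathcal P)$ be the $\mathcal S^2$-module $\operatorname{Hom}^\bullet(\mathcal P,-)$. Restricted to $\mathcal S^2$, $H$ is a right module, and composition gives
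$$\operatorname{ev}_{\mathcal P}:H\otimes_{\mathcal S^2}h(\mathcal P)\to H(\mathcal P).$$
By adjunction, $h(\mathcal P_0)(M\boxtimes\Phi N)=\operatorname{Hom}^\bullet(1,N*M)$. So the source of $\operatorname{ev}_{\mathcal P_0}$ is $\mathcal T(K,K')$. By the preceding paragraph its target is $\operatorname{Hom}^\bullet(\operatorname{ch}K,\operatorname{ch}K')$, and by the naturality of $c$ we have $\operatorname{ev}_{\mathcal P_0}=\tau$.

**2.4.** Call $\mathcal P$ *even* if $h(\mathcal P)$ and $H(\mathcal P)$ are even. Call it *good* if in addition $\operatorname{ev}_{\mathcal P}$ is bijective and $\operatorname{Tor}_i^{\mathcal S^2}(H,h(\mathcal P))=0$ for $i>0$. A triangle $\mathcal P'\to\mathcal P\to\mathcal P''\to$ of even objects gives short exact sequences under $h$ and $H$. The long exact sequence of Tor then shows that, if $\mathcal P''$ is good, $\mathcal P$ is good exactly when $\mathcal P'$ is.

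The objects $E_a\boxtimes E_{a'}$ are good, since their modules $h$ are representable. By 1.3(a),
$$H(\Delta_a\boxtimes\Delta_{a'})=\operatorname{Hom}^\bullet(\Delta_a*K,K'*\Delta_{a'}^{-1})\tag{a}$$
is a space of the kind described in 1.2(a). So $\Delta_a\boxtimes\Delta_{a'}$ is even. The cone of its map to $E_a\boxtimes E_{a'}$ is built from even shifts of such objects with smaller support. By induction, $\Delta_a\boxtimes\Delta_{a'}$ is good.

Up to even shifts, $\mathcal P_0=\iota_!\mathbb K$, where $\iota(x,y)=((x,y),(Fy,Fx))$. Filter $\mathbb K$ by the strata. A component of a stratum is the classifying stack of a group, and on it $\iota$ is the graph of an isomorphism onto another such component. In the direct image, the unipotent radical of this group contributes an even shift. The component group contributes a direct sum of local systems. The maximal torus contributes a torsor with Chern classes
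$$f_i=\xi_i\otimes1-1\otimes\Phi(\xi_i),\qquad\xi_1,\dots,\xi_k\text{ a basis of }V,$$
the two factors referring to the outer points $x,x'$. Hence $\mathcal P_0$ is an iterated extension of even shifts of objects $\mathcal Q_k$, where $\mathcal Q_0=\Delta_a\boxtimes\Delta_{a'}$ and there are Gysin triangles
$$\mathcal Q_i\to\mathcal Q_{i-1}[-2]\xrightarrow{f_i}\mathcal Q_{i-1}\to .$$

The $f_i$ form a regular sequence on $h(\mathcal Q_0)$, whose values are free over $R\otimes R$. On each step of the filtration 1.2(a) of (a), they act as $\xi_i-w\Phi(\xi_i)$ for some $w\in W$. These elements form a basis of $V$, because $w\Phi$ is $q^{\pm1}$ times an operator of finite order. So the $f_i$ also form a regular sequence on $H(\mathcal Q_0)$. Therefore each $\mathcal Q_i$ is even, hence good, and $\mathcal P_0$ is good. This proves 2.2(a).

Let $h_v$ be $h(\mathcal P_0)[v,v^{-1}]$, with the action of a morphism $g$ in the second factor multiplied by $v^{-\deg g}$. Then $\mathcal T_v(K,K')=H\otimes h_v$. Now 2.2(b) follows from the exact sequence $0\to h_v\xrightarrow{v-1}h_v\to h(\mathcal P_0)\to0$ and the vanishing of $\operatorname{Tor}_1$.

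**2.5.** By 2.2(a), the algebra $\mathcal T(\mathbb E,\mathbb E)$ is a product of matrix algebras indexed by $\mathcal E$. The simple module attached to $\rho\in\mathcal E$ is given by $\rho(K)=\operatorname{Hom}^\bullet(\rho,\operatorname{ch}K)$. Since $\mathcal P_0$ is even, $\rho$ occurs in the complexes $\operatorname{ch}(E_a)$ in degrees $i$ of one parity only. We set $\operatorname{sg}(\rho)=(-1)^i$.

Let $\mathcal O=\mathbb K[[v-1]]$ and $\mathbf A=\mathcal T_v(\mathbb E,\mathbb E)$. In 2.2 it suffices to take $M,N$ among the $IC_a$, so each graded piece of $\mathbf A$ is finitely generated. By 2.2(b), $\mathbf A\otimes\mathcal O$ is free of finite rank. Lifting idempotents, we obtain:

(a) *$\mathbf A\otimes\mathcal O$ is a product of matrix algebras over $\mathcal O$ indexed by $\mathcal E$. For any field $\Omega\supset\mathcal O$, this identifies $\mathcal E$ with the set of simple $\mathbf A\otimes\Omega$-modules.*

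## 3. Twisted induction

**3.1.** A *Levi datum* is a pair $(I,w)$, where $I$ is a set of simple reflections, $w$ is shortest in $W_Iw$, and $wF(I)w^{-1}=I$. Let $P\supset L$ be the standard parabolic and Levi subgroups of type $I$ in $G$, resp. $G^*$, and let $F_L=\operatorname{ad}(\dot w)F$. Every $F$-stable Levi subgroup, together with a parabolic subgroup having it as a complement, is conjugate to such a triple $(L,P,F_L)$. The same datum describes dual Levi and parabolic subgroups in (I) and (II). The pair $(L,F_L)$ defines a setting of the same kind, whose objects we mark with a subscript $L$.

We have $\mathcal X=\mathcal X_L\times_{\mathcal Y_L}\mathcal Y_P$. The fibres of $\mathcal Y_P\to\mathcal Y_L$ are classifying stacks of connected unipotent groups. So pullback identifies $\mathcal D_L$ with the monoidal subcategory of $\mathcal D$ supported on the strata in $W_I$.

Let $\mathcal Y_w=\mathcal Y_{P\cap\dot wF(P)\dot w^{-1}}$ be the locus of relative position $w$ in $\mathcal Y_P\times_{\mathcal Y}\mathcal Y_{F(P)}$. Its inverse image in $\mathcal X^2$ is $\mathcal X_L^2\times_{\mathcal Y_L}\mathcal Y_w$, the union of the strata in $W_Iw$. Let $j:\mathcal D_L\to\mathcal D$ be pullback to this locus followed by extension by zero. It is fully faithful, and base change gives associative isomorphisms
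$$j(M*K*\Phi_LN)\cong M*j(K)*\Phi N,\qquad M,K,N\in\mathcal D_L.\tag{a}$$
Also $j(1)=\bigoplus_t\Delta_{(w,t)}$.

Let $\Lambda_w$ be the stack of $y\in\mathcal Y_P\times_{\mathcal Y}\Lambda$ with $(y,Fy)\in\mathcal Y_w$. It maps to $\Lambda_L$ and to $\Lambda$. Let $\mathbf R:D(\Lambda_L)\to D(\Lambda)$ be pullback followed by direct image with compact support. The locus of points of $\mathcal X_\Lambda^k$ whose coordinates all lie over one point of $\Lambda_w$ is $(\mathcal X^k_L)_{\Lambda_L}\times_{\Lambda_L}\Lambda_w$. On it the substitution of 2.1 is the base change of the substitution for $L$. Hence:

(b) *There is a natural isomorphism $\operatorname{ch}\circ j\cong\mathbf R\circ\operatorname{ch}_L$ which, by means of (a), identifies $c_{N,jK}$ with $\mathbf R(c_{N,K})$ for $N,K\in\mathcal D_L$.*

**3.2.** We identify $\mathbf R$ on Grothendieck groups. After conjugation, $L$ is $F$-stable and $P=LU$. In (I), $\Lambda_w=[G^F\backslash\mathbb Y/L^F]$, so $\mathbf R=R_L^G$.

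In (II), $\Lambda_w$ is the quotient by $G^{*F}\times L^F$ of the variety of triples $(s,gU,s')$, where $s\in G^{*F}$, $s'\in L^F$, $s^n=1$, $gU\in\mathbb Y$ and $g^{-1}sg\in s'U$. Changing $g$ within $gU$, we may assume $g^{-1}sg=s'$. Then $g^{-1}F(g)\in UF(U)\cap Z(s')$. As $U\cap F(U)$ is connected unipotent and $s'$ has order prime to $p$, this set is $U'F(U')$ with $U'=U\cap Z(s')$. It lies in $Z(s')^0$, so $s$ and $s'$ are $G^{*F}$-conjugate by Lang's theorem. For $s=s'$ we obtain the variety $\mathbb Y$ of $Z(s)$ and $U'$. Thus, with $Z_L(s)=L\cap Z(s)$,
$$\mathbf R(s,u)=(s,R_{Z_L(s)}^{Z(s)}u).$$

**3.3.** Let $C^\bullet$ be the resolution of $j(1)$ from 1.4, with its summand of label $t$ formally shifted by $d(w,t)$. Thus $C^0=\bigoplus_tIC_{(w,t)}$. The set of positive roots made negative by $w$ is $W_{F(I)}$-stable, so $d(w,t)$ is constant on $W_{F(I)}$-orbits. Hence 3.1(a) gives isomorphisms of degree $0$ in $K^b(\mathcal S)$,
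$$b_N:\Phi_LN*C^\bullet\to C^\bullet*\Phi N,$$
which are natural and multiplicative in $N\in\mathcal S_L$. We show:

(a) *The functor $K\mapsto K*C^\bullet$ from $\mathcal S_L$ to $K^b(\mathcal S)$ is fully faithful.*

(b) *$h(\Delta_{(w,t)})$ is the quotient of $h(E_{(w,t)})$ by the span of the morphisms factoring through some $E_{(y,t')}$ with $y$ shorter than $w$.*

Since $K*C^\bullet$ resolves $jK$, the space of morphisms $K*C^\bullet\to K'*C^\bullet$ is the kernel of
$$\operatorname{Hom}^\bullet(jK,K'*C^0)\to\operatorname{Hom}^\bullet(jK,K'*C^1).$$
The complex $K'*C^1$ and the cone of $jK'\to K'*C^0$ are supported on the boundary of the union of the strata in $W_Iw$. So the second space is zero, and the first is $\operatorname{Hom}^\bullet(jK,jK')=\operatorname{Hom}^\bullet(K,K')$. This proves (a). Statement (b) follows from the presentation by $C^0,C^1$ and the vanishing of $\operatorname{Hom}^\bullet(\Delta_{(w,t)},E_{(y,t')})$ for such $y$.

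**3.4.** For a symbol $\eta\otimes\psi\in\mathcal T_{L,v}(K,K')$, choose a chain map $\psi^\bullet$ representing
$$M*K*C^\bullet*\Phi N\xrightarrow{b_N^{-1}}M*K*\Phi_LN*C^\bullet\xrightarrow{\psi}K'*C^\bullet.$$
The symbols $\eta\otimes\psi^i$ form a chain map of complexes in $\mathcal T_v$, well defined up to homotopy. As $b$ has degree $0$ and is natural and multiplicative, this defines a functor
$$\operatorname{Ind}:\mathcal T_{L,v}\to K^b(\mathcal T_v),\qquad K\mapsto K*C^\bullet .$$

Let $\lambda\in\mathcal E_L$ and $\rho\in\mathcal E$. Choose a primitive idempotent $\mathbf e\in\mathbf A_L\otimes\mathcal O$ belonging to $\lambda$, and let $\tilde\rho$ be the $\mathcal O$-free module lifting $\rho$. Set
$$[\lambda:\rho]=\sum_i(-1)^i\operatorname{tr}(\operatorname{Ind}(\mathbf e),\tilde\rho(\mathbb E_L*C^i))\in\mathcal O.$$
Over a field $\Omega\supset\mathcal O$, $\operatorname{Ind}(\mathbf e)$ is idempotent on cohomology. So $[\lambda:\rho]$ is an integer, determined by $\operatorname{Ind}\otimes\Omega$ and the two simple modules over $\Omega$. We show:
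$$[\lambda:\rho]=\operatorname{sg}(\lambda)\operatorname{sg}(\rho)\langle\mathbf R\lambda,\rho\rangle.\tag{a}$$

Being an integer, the left side can be computed at $v=1$. Let $A=j(\mathbb E_L)$ and let $\eta\otimes\psi$ be a symbol in $\mathcal T_L(\mathbb E_L,\mathbb E_L)$. By 3.1(a), $\psi$ gives a map $M*A*\Phi N\to A$. The formula for $\tau$ then gives an endomorphism of $\operatorname{ch}A$, which is $\mathbf R(\tau_L(\eta\otimes\psi))$ by 3.1(b).

By 1.4 this map extends to the triangles of the resolution $\mathbb E_L*C^\bullet$, with components $\psi^i$. Applying the formula for $\tau$, we obtain endomorphisms of the long exact sequences for $\operatorname{Hom}^\bullet(\rho,\operatorname{ch}(-))$. Hence the alternating trace on $\operatorname{Hom}^\bullet(\rho,\operatorname{ch}A)$ is
$$\operatorname{sg}(\rho)\sum_i(-1)^i\operatorname{tr}(\eta\otimes\psi^i,\rho(\mathbb E_L*C^i)).$$
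By linearity this applies to $\mathbf e$. Since $\tau_L(\mathbf e)$ projects onto one copy of $\lambda$, the alternating trace is then $\operatorname{sg}(\lambda)\langle\mathbf R\lambda,\rho\rangle$. This proves (a).

## 4. Comparison of Hecke categories

**4.1.** We show:

(a) *Two graded monoidal equivalences between categories of the form $\mathcal S_t$ which induce the same map on $R$ are isomorphic by a unique monoidal isomorphism of degree $0$.*

(b) *A natural automorphism of degree $0$ of the identity of $\mathcal S_t$, or of $*:\mathcal S_t\times\mathcal S_t\to\mathcal S_t$, is a scalar.*

By 1.3(c) we may work with Soergel bimodules. Let $\mathbb B=R\otimes_{R^{W_t}}R$, with multiplication map $\varepsilon:\mathbb B\to R$. For every Soergel bimodule $K$ we have $\operatorname{Hom}^\bullet(\mathbb B,K)=K$. The tensor product of elements is recovered from the unique map $\mathbb B\to\mathbb B\otimes_R\mathbb B$ of degree $0$ compatible with $\varepsilon$.

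An autoequivalence $\Xi$ which is trivial on $R$ is $R\otimes R$-linear. Up to shift, $\mathbb B$ is the only indecomposable object whose endomorphism module has the graph of the longest element in its support. So there is a unique isomorphism $\mathbb B\cong\Xi\mathbb B$ compatible with $\varepsilon$. It yields a monoidal isomorphism
$$K=\operatorname{Hom}^\bullet(\mathbb B,K)\to\operatorname{Hom}^\bullet(\Xi\mathbb B,\Xi K)=\Xi K .$$

An automorphism as in (b) multiplies the lowest degree vector of $\mathbb B$, or of $\mathbb B\otimes_R\mathbb B$, by a scalar. By naturality it multiplies every element of $K$, or of $K\otimes_RK'$, by that scalar. This proves (b). A monoidal automorphism of the identity is $1$ on the unit object, which gives the uniqueness in (a).

**4.2.** We show:

(a) *There are isomorphisms $E_\beta*E_\gamma\cong E_{\beta\gamma}$ and $\Phi E_\beta\cong E_{F\beta}$ of degree $0$, the first associative and the second compatible with the first.*

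In (II), $E_\beta$ is the constant sheaf on the graph of an isomorphism between two components of $\mathcal X$ over $\mathcal Y$. These isomorphisms compose as the blocks do and are permuted by $F$, so (a) is clear.

In (I) we use the Whittaker model, following the corrected version of [LY]. Let $U^-$ be the unipotent radical of the Borel subgroup opposite to $B$. Choose coordinates on its simple root subgroups which $F$ permutes up to powers of $p$. The Artin–Schreier sheaf over $\mathbb F_p$ of their sum is then $F$-invariant. Complexes on $[G/\tilde B]$ equivariant for this sheaf form a right $\mathcal D$-module category. They are clean extensions from the open $U^-$-orbit, so this category is a sum of copies of the derived category of vector spaces, with generators $\omega_t$, $t\in T_n^*$. Fix isomorphisms $F_*\omega_t\cong\omega_{Ft}$.

For $\beta:t\to t'$, the space $\operatorname{Hom}^\bullet(\omega_t,\omega_{t'}*E_\beta)$ is a line, since $E_\beta$ is invertible. Choose a nonzero vector in each such line. Composition multiplies the lines associatively, and $F_*$ respects the multiplication. By 1.3(b), isomorphisms as in (a) exist and are unique up to scalars. Normalize them so as to match the chosen vectors. Both sides of each required identity then match the chosen vectors, so they are equal.

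**4.3.** Consider two settings with the same $W$, $T_n^*$ and $W_t$, and with the same action of $F$ on $W$ and $T^*_n$. Objects of the second are marked with a prime. We call them *similar with ratio $v_0\in\mathbb K^\times$* if there is a $W$-equivariant isomorphism $\kappa:V\to V'$ with $\Phi'\kappa=v_0^2\kappa\Phi$.

The settings (I) and (II) are similar with ratio $q$. Indeed, $\Phi=q^{-1}\phi^{-1}$ on $V$, while $\Phi'$ is the transpose of $q\phi$. A nondegenerate form invariant under $W$ and $\phi$ identifies this transpose with $q\phi^{-1}$.

A *comparison* is a graded monoidal equivalence $\Psi:\mathcal S\to\mathcal S'$, together with a monoidal isomorphism $\Psi\Phi_{v_0}\cong\Phi'\Psi$ of degree $0$. We require that $\Psi IC_a\cong IC'_a$ and that $\Psi$ induce one such $\kappa$ on all the $\operatorname{End}^\bullet(1_t)$. We show:

(a) *For each $\kappa$ there is a comparison inducing $\kappa$.*

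By 1.3(c), $\kappa$ gives equivalences $\Psi_t:\mathcal S_t\to\mathcal S'_t$. For $\beta:t\to t'$, conjugation by $E_\beta$ is a monoidal equivalence $\operatorname{ad}_\beta:\mathcal S_t\to\mathcal S_{t'}$, acting on $R$ by the shortest element of $\beta$. By 4.1(a) there are unique monoidal isomorphisms
$$\Psi_{t'}\operatorname{ad}_\beta\cong\operatorname{ad}'_\beta\Psi_t,\qquad\Psi_{Ft}\Phi_{v_0}\cong\Phi'\Psi_t .$$
The functor $K\mapsto E_\beta*K$ identifies $\mathcal S_t$ with the block $\beta$. By 4.2(a), the product and $\Phi$ are then given by
$$(E_\beta*K)*(E_\gamma*K')=E_{\beta\gamma}*(\operatorname{ad}_\gamma^{-1}K*K'),\qquad\Phi(E_\beta*K)=E_{F\beta}*\Phi K.$$
Set $\Psi(E_\beta*K)=E'_\beta*\Psi_tK$. The displayed isomorphisms supply the monoidal structure and the commutation with $\Phi$. By 4.2(a), each coherence condition reduces to an equality of two monoidal isomorphisms between equivalences of categories $\mathcal S_t$. It holds by the uniqueness in 4.1(a). This proves (a).

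Fix once and for all a field $\Omega\supset\mathbb K(v)$ and $\mathbb K[v]$-embeddings $\mathbb K[[v-c]]\to\Omega$ for all $c\in\mathbb K^\times$. A comparison induces an equivalence $\mathcal T_v\cong\mathcal T'_{v/v_0}$. Applying 2.5(a) at $v=1$ and at $v=v_0$, we obtain a bijection $\mathcal E\to\mathcal E'$, $\rho\mapsto\rho'$. We set $\delta(\rho)=\operatorname{sg}(\rho)\operatorname{sg}(\rho')$.

**4.4.** We show:

(a) *For any comparison $\Psi$ and any Levi datum, there is a comparison $\Psi_L$ of the two settings for $L$, with the same ratio, such that*
$$\langle\mathbf R\lambda,\rho\rangle=\delta(\lambda)\delta(\rho)\langle\mathbf R'\lambda',\rho'\rangle\qquad(\lambda\in\mathcal E_L,\ \rho\in\mathcal E).$$

As a monoidal functor, $\Psi_L$ is the restriction of $\Psi$ to $\mathcal S_L$. By 3.3(b), the complexes $\Psi C^\bullet$ and $C'^\bullet$ resolve the same module. Fix the resulting isomorphism between them in $K^b(\mathcal S')$. Using $b$, the commutation of $\Psi$ with $\Phi$, and $b'$, we get
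$$\Psi\Phi_{L,v_0}N*C'^\bullet\cong\Psi(C^\bullet*\Phi_{v_0}N)\cong C'^\bullet*\Phi'\Psi N\cong\Phi'_L\Psi N*C'^\bullet .$$
By 3.3(a), this comes from a unique natural isomorphism $\Psi_L\Phi_{L,v_0}\cong\Phi'_L\Psi_L$. It is monoidal because $b$ and $b'$ are multiplicative. Thus $\Psi_L$ is a comparison, and by its construction $\Psi$ carries $b$ to $b'$. Hence $\Psi\circ\operatorname{Ind}\cong\operatorname{Ind}'\circ\Psi_L$. Over $\Omega$ this gives $[\lambda:\rho]=[\lambda':\rho']$, and (a) follows from 3.4(a).

**4.5.** We show:

(a) *The permutation of $\mathcal E$ defined by a comparison $\Xi$ of (II) with itself, of ratio $1$, has the form $(s,u)\mapsto(s,u\otimes\xi_s)$, where $\xi_s$ is a character of $A_s=Z(s)^F/Z(s)^{0F}$.*

Assume first that $\kappa=1$. Use 4.1(a) on the $\mathcal S_t$, and choose isomorphisms $\Xi E_\beta\cong E_\beta$. We may then assume that $\Xi$ is the identity as a functor. By 4.1(b), its monoidal structure and its commutation with $\Phi$ are given by scalars depending only on blocks.

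Fix $s$ and a component $c$ of the fibre of $\mathcal X\to\mathcal Y$ at $s$. Let $\gamma$ be the block of $(c,Fc)$ and let $K=\bigoplus_{a\in\gamma}IC_a$. The components $c_1$ with $(c_1,Fc_1)$ in $\gamma$ form a torsor under $A_s$. By Lang's theorem, $\operatorname{ch}K$ is supported on the class of $s$. It is induced from a representation of $Z(s)^{0F}$ which contains every unipotent representation.

Therefore $\mathcal T(K,K)=\operatorname{End}^\bullet(\operatorname{ch}K)$ is graded by $A_s$. The product of any two graded pieces is nonzero, as one sees on the part induced from the unit representation. A symbol $\eta\otimes\psi$ with $M$ in a given block moves the components $c_1$ as that block does. So this grading is the grading by the block of $M$, and $\Xi$ acts on each piece by a scalar. These scalars form a character of $A_s$, since $\Xi$ is an algebra automorphism. Such an automorphism permutes the constituents of the induced representation by tensoring with this character or its inverse. This proves (a) for $\kappa=1$.

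In general, the possible $\kappa$ form the centralizer $\Gamma$ of $W$ and $\Phi$ in $GL(V)$. This is a product of general linear groups over $\mathbb K$, so it has no proper subgroup of finite index. Let $\Pi$ be the finite group of permutations defined by all comparisons, and $\Pi_1$ the normal subgroup defined by those with $\kappa=1$. By 4.3(a), $\Pi/\Pi_1$ is a quotient of $\Gamma$. Hence $\Pi=\Pi_1$, and (a) follows.

## 5. Jordan decomposition

**5.1.** Levi subgroups $L\subset G$ are now $F$-stable and come with a dual Levi subgroup $L^*\subset G^*$. For $s\in L^{*F}$ we write $Z_L(s)=L^*\cap Z(s)$. A parabolic subgroup with complement $L$ determines a dual one with complement $L^*$, and these are used to form $R_L^G$ and $R_{Z_L(s)}^{Z(s)}$. For $u\in\mathcal U(Z_L(s)^F)$ and a character $\xi$ of $A_s$ we have
$$R_{Z_L(s)}^{Z(s)}(u\otimes\xi)=R_{Z_L(s)}^{Z(s)}(u)\otimes\xi,\qquad\langle R_{Z_L(s)}^{Z(s)}u,1\rangle=\langle u,1\rangle.\tag{a}$$
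The first identity comes from the equivariant map $\mathbb Y\to A_s$. For the second, replace $\mathbb Y$ by the affine fibration $\{g;g^{-1}F(g)\in F(U)\}$ over it. Its quotient by $Z(s)^F$ is the affine space $F(U)$.

When $F$ is a Frobenius map we shall use the Mackey formula for twisted induction, proved in [BM] for $q>2$ and in [Co, Theorem 1.1] in general. It implies that $R_L^G$ does not depend on the parabolic subgroup. It is needed only in 5.2(d) and for the uniqueness in 6.2(b).

**Theorem 5.2.** *To each Levi subgroup $L$ of $G$, including $G$, and each semisimple $s\in L^{*F}$, one can attach a nonempty set $\mathcal J(L,s)$ of bijections $\mathcal E(L^F,s)\to\mathcal U(Z_L(s)^F)$ with the following properties.*

(a) *The characters of $Z_L(s)^F/Z_L(s)^{0F}$ act simply transitively on $\mathcal J(L,s)$ by tensor product.*

(b) *Let $M$ be an $F$-stable Levi complement of a parabolic subgroup $Q$ of $L$, let $s\in M^{*F}$, and let $J_L\in\mathcal J(L,s)$. There is a unique $J_M\in\mathcal J(M,s)$ such that*
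$$J_L\circ\epsilon_L\epsilon_MR_M^L=\epsilon_{Z_L(s)}\epsilon_{Z_M(s)}R_{Z_M(s)}^{Z_L(s)}\circ J_M .$$

(c) *Let $\sigma,\sigma^\vee$ be dual bijective endomorphisms of $(G,B,T)$ and $(G^*,B^*,T^*)$ commuting with $F$. If $J\in\mathcal J(G,s)$, then $\rho\circ\sigma\mapsto(J\rho)\circ(\sigma^\vee)^{-1}$ belongs to $\mathcal J(G,\sigma^\vee(s))$.*

(d) *Assume that $F$ is a Frobenius map. Every $J_G\in\mathcal J(G,s)$ extends uniquely to a family $J_L\in\mathcal J(L,s)$, indexed by the Levi subgroups with $s\in L^*$, which satisfies the identity in (b) for all $M\subset L$ and all $Q$.*

**5.3.** Take $n=|G^F|_{p'}$, for $G$ and for all its Levi subgroups. By 4.3(a) there is a comparison of (I) with (II) of ratio $q$. It gives a bijection $\rho\mapsto(s,u)$ from $\operatorname{Irr}(G^F)$ to the classes of pairs with $u\in\mathcal U(Z(s)^F)$.

For a torus, the simple sheaves are the nonzero $\operatorname{ch}(1_t)$, which lie in degree $0$. So any comparison gives the usual duality of finite tori, with $\delta=1$. Let $(T_1,\theta)$ correspond to $(T_1^*,s_1)$. By 4.4(a) and 3.2, $\langle R_{T_1}^G\theta,\rho\rangle=0$ unless $s_1$ is conjugate to $s$, and for $s_1=s$ we have
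$$\langle R_{T_1}^G\theta,\rho\rangle=\delta(\rho)\langle R_{T_1^*}^{Z(s)^0}1,u|_{Z(s)^{0F}}\rangle.\tag{a}$$
Thus $\rho\in\mathcal E(G^F,s)$, and we have a bijection $\mathcal E(G^F,s)\to\mathcal U(Z(s)^F)$.

For a connected reductive group $H$ and a representation $\chi$ of $H^F$, we have by [DL, 7.5]
$$|H^F|_p\,\chi(1)=\sum_{(T_1,\theta)}\epsilon_H\epsilon_{T_1}\langle R_{T_1}^H\theta,\chi\rangle.\tag{b}$$
Apply this to $G$ and to $Z(s)^0$. Corresponding classes of pairs $(T_1,\theta)$ and $(T_1^*,s_1)$ have the same size, so (a) gives
$$\rho(1)=\delta(\rho)\epsilon_G\epsilon_{Z(s)}|G^{*F}:Z(s)^F|_{p'}\,u(1).$$
Degrees are positive, hence
$$\delta(\rho)=\epsilon_G\epsilon_{Z(s)}.\tag{c}$$

**5.4.** Define $\mathcal J(G,s)$ to be the set of all twists, by characters of $A_s$, of the bijections given by comparisons of ratio $q$. Define $\mathcal J(L,s)$ in the same way. These sets do not depend on the choice of $(T,B)$ or $(T^*,B^*)$, since any two choices are rationally conjugate. Two comparisons differ by a comparison of (II) with itself, so 4.5(a) proves 5.2(a).

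For 5.2(b) we may assume $L=G$. Existence follows from 4.4(a), 3.2 and 5.3(c) when $J_G$ comes from a comparison, and then from 5.1(a) for its twists. By 5.1(a) again:

(a) *$J_M^{-1}(1)$ is the only $\lambda\in\mathcal E(M^F,s)$ with $\langle R_M^G\lambda,J_G^{-1}(1)\rangle\ne0$.*

By 5.2(a), $J_M$ is determined by $J_M^{-1}(1)$. This gives uniqueness.

In 5.2(c), the automorphisms $\sigma^{-1}$ of (I) and $\sigma^\vee$ of (II) act in the same way on $W$ and $T_n^*$. So they transport a comparison to a comparison, and 5.2(c) follows.

For 5.2(d), define $J_L$ from $J_G$ by 5.2(b). By (a) and the independence of $R_L^G$ from the parabolic subgroup, $J_L$ does not depend on that subgroup. Let $M\subset L$, and let $J'\in\mathcal J(M,s)$ be obtained from $J_L$ and some $Q$ by 5.2(b). Put $\lambda=J'^{-1}(1)$. By transitivity of induction and (a),
$$\langle R_M^G\lambda,J_G^{-1}(1)\rangle=\pm\langle R_M^L\lambda,J_L^{-1}(1)\rangle\ne0 .$$
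Hence $\lambda=J_M^{-1}(1)$ and $J'=J_M$. The theorem is proved.

**5.5.** When $M$ is a maximal torus, 5.2(b) is the multiplicity formula of [L3, Theorem 5.2]. The parameters used there are pairs consisting of an $A_s$-orbit in $\mathcal U(Z(s)^{0F})$ and a character of its stabilizer. Comparing cardinalities shows that each element of $\mathcal U(Z(s)^{0F})$ extends to its inertia group in $Z(s)^F$. So the two sets of parameters agree.

## 6. Cuspidal pairs

**6.1.** Let $F$ be a Frobenius map and let $e\ge1$. We use the terminology of [BMM]. For an $F$-stable torus $S$, let $S_e$ be its largest subtorus whose order polynomial is a power of the $e$-th cyclotomic polynomial. The centralizers of the tori $S_e$ are the *$e$-split* Levi subgroups. Let ${}^*R_L^G$ be the adjoint of $R_L^G$. A representation $\rho\in\operatorname{Irr}(G^F)$ is *$e$-cuspidal* if ${}^*R_L^G\rho=0$ for all proper $e$-split $L$. An *$e$-cuspidal pair* $(L,\lambda)$ consists of an $e$-split $L$ and an $e$-cuspidal $\lambda\in\operatorname{Irr}(L^F)$.

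**Theorem 6.2.** *Let $\rho\in\operatorname{Irr}(G^F)$.*

(a) *$\rho$ is $e$-cuspidal if and only if ${}^*R_S^G\rho=0$ for every $F$-stable maximal torus $S$ such that $S_e$ is not central in $G$.*

(b) *There is an $e$-cuspidal pair $(L,\lambda)$ with $\langle R_L^G\lambda,\rho\rangle\ne0$, and it is unique up to $G^F$-conjugacy.*

Suppose that $\rho\in\mathcal E(G^F,s)$, that $(\operatorname{cen}(Z(s)^0)^0)_e$ is central in $G^*$, and that $J\rho$ lies over $e$-cuspidal representations of $Z(s)^{0F}$. By 5.3(a), $\rho$ satisfies the condition in (a), so it is $e$-cuspidal. This is the converse of [CE1, 1.10] which was conjectured in [CE1, 1.11].

**6.3.** Keep $n$ as in 5.3. Let $m$ be odd and congruent to $1$ modulo the order of $\phi$ and the order of $F$ on $T_n^*$. The settings (I) for $F$ and for $F^m$ are similar with ratio $q^{(1-m)/2}$. Whether a Levi datum is $e$-split, or whether $S_e$ is central, is the same question for both, since $\phi^m=\phi$.

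By 4.4(a), applied to $G$ and to its Levi subgroups, a comparison preserves $e$-cuspidality, the condition in 6.2(a), and the relation $\langle R_L^G\lambda,\rho\rangle\ne0$. It also preserves conjugacy of $e$-cuspidal pairs. Indeed, an intersection of $e$-split Levi subgroups sharing a maximal torus is $e$-split. So by the Mackey formula, two $e$-cuspidal pairs are conjugate exactly when $\langle R_L^G\lambda,R_{L_1}^G\lambda_1\rangle\ne0$.

Take $m$ large. By Zsigmondy's theorem, $q$ has order $em$ modulo some prime $r$, and $r>m$. Replace $F$ by $F^m$. It suffices to prove the theorem for $\rho\in\mathcal E$, assuming that $q$ has order $e$ modulo a prime $r$ which is as large as we wish compared with $n$, $\phi$ and the root datum.

**6.4.** In this case we use the block-theoretic method of [BMM], [CE1]. For large $r$, the Sylow $r$-subgroups of $G^F$ are abelian and centralizers of $r$-subgroups are $e$-split Levi subgroups. Moreover $|S^F|_r=|S_e^F|_r$ for every $F$-stable torus $S$ (see [CE2, Chs. 13, 22]).

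For $e$-split $L$, let $D_L$ be the Sylow $r$-subgroup of $\operatorname{cen}(L)^F$. It acts trivially on every member of $\mathcal E_L$, as $r\nmid n$. Let $x\in L^F$ have $r$-part $x_r$, and take a maximal torus of $L$ containing $x_r$. Each root outside $L$ is nontrivial on the elements of order $r$ in $D_L$. Since $r$ exceeds the number of roots, there is $z\in D_L$ such that the centralizer of $zx_r$ lies in $L$. For such $z$, the character formula for twisted restriction [GM, §3.3] gives
$$({}^*R_L^G\rho)(x)=({}^*R_L^G\rho)(zx)=\rho(zx).\tag{a}$$

An $e$-cuspidal $\rho$ satisfies the condition in 6.2(a), by transitivity. Conversely, assume that condition, and group the terms of 5.3(b) by conjugacy classes of tori. Each class which contributes has size divisible by $|G^F:D_G|_r$. So $\rho$ has defect zero as a character of $G^F/D_G$. A character of defect zero vanishes on elements with nontrivial $r$-part, so by (a) it is $e$-cuspidal. This proves 6.2(a). It also shows that a member of $\mathcal E_L$ is $e$-cuspidal exactly when it has defect zero on $L^F/D_L$.

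Let $\mathbf b$ be the $r$-block of $\rho$, let $(D,\mathbf b_L)$ be a maximal $\mathbf b$-Brauer pair, and let $L$ be the centralizer of $D$ in $G$. Then $D=D_L$, and $\mathbf b_L$ contains a unique character $\lambda$ trivial on $D$. It has defect zero on $L^F/D$. Choose $z\in D$ with centralizer $L$.

Now $(z,\mathbf b_L)$ is a major subsection, and every character of a block has a nonzero generalized decomposition number at each major subsection [Br]. So the $\mathbf b_L$-part of the function $x\mapsto\rho(zx)$ on $r$-regular elements is nonzero. By (a), ${}^*R_L^G\rho$ has a constituent in $\mathbf b_L$, and this can only be $\lambda$. This proves existence in 6.2(b).

Conversely, let $(L,\lambda)$ be any $e$-cuspidal pair with $\langle R_L^G\lambda,\rho\rangle\ne0$, and let $\mathbf b_L$ be the block of $\lambda$. The $\mathbf b_L$-part of ${}^*R_L^G\rho$ is a nonzero multiple of $\lambda$. By (a) and Brauer's second main theorem, $(D_L,\mathbf b_L)$ is a $\mathbf b$-Brauer pair. It is maximal, since $\mathbf b_L$ has defect group $D_L$ and the defect groups of $\mathbf b$ are abelian. Maximal pairs are conjugate, and $(D_L,\mathbf b_L)$ determines $(L,\lambda)$. This completes the proof of Theorem 6.2.
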